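\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,booktabs,enumitem}
\usepackage[authoryear]{natbib}
\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\N{\mathcal{N}}
\newcommand{\tr}{^{\intercal}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Computational Breakdown Point of\\ Robust Principal Component Analysis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Robust principal component analysis aims at estimators that are fast and have a high breakdown point in every dimension. We determine how far these aims are compatible for Gaussian data. Suppose that $n=p^\kappa$ observations in $\R^p$ are available, and that the variance in every direction must be estimated within a constant factor. Without computational limits, the breakdown point is $1/2$ for every $\kappa>1$. We construct a polynomial time estimator with breakdown point at least $1/3$ for $\kappa>2$, at least $7/15$ for $\kappa>4$, and $1/2$ for $\kappa>6$. Lower bounds for statistical query algorithms and low degree polynomials match each of these fractions and exponents. The same thresholds govern the leading $r$ principal components, with powers of $r$ in place of powers of $p$. The result extends to a minority $\alpha$ of clean observations: a list of at most $1/\alpha$ estimates, one of them accurate, can be computed from $O(p^{2k}\log p)$ observations whenever $\alpha>(2k)!!/(2k+1)!!$. The lower bounds again match the exponent, except at the threshold values themselves.
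\end{abstract}

\section{Introduction}\label{sec:intro}

Principal component analysis (PCA) describes a $p$-variate distribution through the eigenvalues $\gamma_1\ge\dots\ge\gamma_p$ and the eigenvectors of its covariance matrix $\Sigma$. The large eigenvalues identify the main modes of variation, and the small ones identify the linear relations among the variables. One outlier can distort the sample covariance matrix without limit. Robust alternatives are therefore compared by their breakdown point, the largest fraction of outliers under which the estimated variances neither explode nor implode.

In high dimension this protection is useful only if it holds uniformly in $p$ and $\Sigma$, at a sample size that can be collected, for an estimator that can be computed. Let the clean data be a sample of size $n=n(p)$ from $\N(\mu,\Sigma)$. We say that an estimator \emph{tolerates} the fraction $\epsilon$ if there is a constant $C$ such that, for all large $p$ and all $(\mu,\Sigma)$, with probability at least $0.9$,
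\begin{equation}\label{eq:tolerate}
C^{-1}\Sigma\preceq\widehat\Sigma\preceq C\Sigma
\end{equation}
whenever at most $\epsilon n$ observations are replaced. Its breakdown point is the supremum of the tolerated fractions. We ask for the highest breakdown point that a polynomial time estimator can have at a given sample size.

\subsection{Existing Literature}

The monotone M-estimators of scatter are easy to compute, but their breakdown point is of order $1/p$ \citep{maronna}. The minimum covariance determinant estimator \citep{rousseeuw} reaches $1/2$, and matrix depth attains the minimax error rate \citep{cgr}, but no polynomial time algorithm is known for either. \citet{hm} give evidence that robust subspace recovery is hard on worst case data. \citet{roy} proposed a PCA based on the density power divergence in order to combine fast computation with a breakdown guarantee free of the dimension. Their breakdown analysis concerns the population functional at a fixed $p$. It leaves open the question above, which is our starting point.

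Algorithms with proven guarantees in high dimension go back to \citet{dkk16} and \citet{lrv}. For the mean under a known covariance bound, every $\epsilon<1/2$ can be handled with a nearly linear sample size; see, for example, \citet{zjs}. For the covariance matrix, the results of \citet{dkk16,dkk18}, \citet{novikov} and \citet{storozhenko} assume that $\epsilon$ is sufficiently small. Even then, statistical query algorithms need about $p^2$ observations \citep{dks17}.

Heavy contamination has been studied under the name of list decoding. Only a fraction $\alpha$ of the data is clean, and the estimator returns a short list of answers. Sum-of-squares methods solve this problem for regression \citep{kkk,ry} and for subspace recovery \citep{bk}. The closest result to ours is that of \citet{ik}, who estimate an arbitrary Gaussian from $p^{\mathrm{poly}(1/\alpha)}$ observations in time $n^{\mathrm{poly}(1/\alpha)}$. The statistical query lower bound of \citet{dkpps} for regression also has the form $p^{\mathrm{poly}(1/\alpha)}$, with a different polynomial. \citet{dklpp} give a spectral algorithm that bounds $\|\widehat\Sigma^{-1/2}\Sigma\widehat\Sigma^{-1/2}-I\|_F$. That guarantee is one-sided, as it permits some variances to be overestimated by an arbitrary factor. To our knowledge, the exponent of $p$ needed for \eqref{eq:tolerate} was known only for small $\epsilon$.

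\subsection{Connection with Gaussian Quadrature and Our Contributions}

Suppose that the clean observations lie near a hyperplane. Their projections on its normal then form a near atom of mass $\alpha=1-\epsilon$. The outliers can conceal this direction by giving the projected data the low order moments of $\N(0,1)$. By the classical theory of moments \citep{akhiezer}, the largest atom compatible with the first $4k$ Gaussian moments is the central weight of the Gauss--Hermite rule with $2k+1$ nodes,
\begin{equation*}
\omega_k=\prod_{j=1}^k\frac{2j}{2j+1};\qquad \omega_0=1,\quad \omega_1=\frac23,\quad \omega_2=\frac8{15},\quad \omega_3=\frac{16}{35}.
\end{equation*}
We show that no other form of contamination requires a larger exponent of $p$ than this one. Our contributions are the following.
\begin{enumerate}
\item If $\alpha>\omega_k$, then $O(p^{2k}\log p)$ observations and $O(n^4)$ operations suffice to estimate $\mu$ and $\Sigma$ with bounded affine invariant error (Theorem~\ref{thm:main}). The matrix $\Sigma$ is arbitrary and may be singular. The output is a single estimate when $\alpha>1/2$, and a list of at most $\lfloor1/\alpha\rfloor$ estimates in general.
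\item For the leading $r$ components under Huber contamination with $\epsilon<1/2$, the sample size drops to $O(p\log p+r^{2k}\log r)$ (Theorem~\ref{thm:pca}).
\item If $\alpha<\omega_{k-1}$, then statistical query algorithms and low degree polynomials fail at every exponent below $2k$ (Theorem~\ref{thm:lower}). Together these results give the breakdown points $0$, $1/3$, $7/15$ and $1/2$ (Corollary~\ref{cor:breakdown}).
\end{enumerate}

The first result is the main one, and it uses several earlier ideas. Downweighting by outlier scores follows \citet{dkk16}. Splitting the data, and filtering with Hermite polynomials, follow \citet{dks18}. Step (S1) below is a version of the algorithm of \citet{dklpp}. Certifying by a polynomial that no large atom exists is the idea of \citet{kkk} and \citet{ry}. Conditioning on directions already found is used for multi-index models by \citet{ckm} and \citet{dikz}. Our addition is a filter that controls only the leading singular values of the Hermite moment matrices, inside a recursion of bounded depth. It loses nothing in either the threshold $\omega_k$ or the exponent $2k$. The lower bound applies the hidden direction method of \citet{dks17} to an extremal quadrature rule.

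Section~\ref{sec:estimator} describes the estimator and Section~\ref{sec:theory} states its properties and the lower bounds. The proofs are collected in the Appendix.

\section{The Estimator}\label{sec:estimator}

We write $\|\cdot\|$ for the Euclidean and operator norms and $\|\cdot\|_F$ for the Frobenius norm of a matrix or tensor. Negative powers of a singular matrix are taken on its range. The polynomials $h_0,h_1,\dots$ are the orthonormal Hermite polynomials for $\N(0,1)$. The symmetric tensors $H_j(x)$ are defined by
\begin{equation}\label{eq:gen}
\exp\left(t\tr x-\|t\|^2/2\right)=\sum_{j\ge0}\frac{\ip{H_j(x)}{t^{\otimes j}}}{\sqrt{j!}}.
\end{equation}
Thus $\ip{H_j(x)}{v^{\otimes j}}=h_j(v\tr x)$ for unit vectors $v$. For standard normal $Z$ we have $\E\ip{A}{H_j(Z)}^2\le\|A\|_F^2$, with equality for symmetric $A$. We count exact arithmetic operations and charge cubic time for a singular value decomposition.

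\subsection{Description of the Model}

Let $Y_1,\dots,Y_n$ be independent with law $\N(\mu,\Sigma)$. The data $X_1,\dots,X_n$ are called \emph{$\alpha$-clean} if $X_i=Y_i$ for all $i$ in a set $G$ with at least $\alpha n$ elements. The set $G$ and the remaining observations may depend on the whole sample. A pair $(\widehat\mu,\widehat\Sigma)$ is \emph{$C$-close} to $(\mu,\Sigma)$ if \eqref{eq:tolerate} holds, $\widehat\mu-\mu$ lies in the range of $\Sigma$, and
\[
\|\Sigma^{-1/2}(\widehat\mu-\mu)\|\le C,\qquad \|\Sigma^{-1/2}(\widehat\Sigma-\Sigma)\Sigma^{-1/2}\|_F\le C.
\]

\subsection{Algorithm for Computation of the Estimator}\label{sec:algorithm}

Fix $k\ge1$ with $\alpha>\omega_k$ and put $m=2k$. The other constants below are specified in Section~\ref{sec:hyper}.

For weights $w\in[0,1]^n$, let $|w|_I=n^{-1}\sum_{i\in I}w_i$ be the mass of an index set $I$, and let $|w|$ be the total mass. Averages with weights proportional to $w$ are denoted by $\E_w$, and $\mu_w,\Sigma_w$ are the weighted mean and covariance matrix. The \emph{standardized} observations are $x_i=\Sigma_w^{-1/2}(X_i-\mu_w)$, regarded as points of $\R^d$, where $d$ is the rank of $\Sigma_w$. We call $w$ \emph{regular} if $\var_w(x\tr Ax)\le K$ for all symmetric $A$ with $\|A\|_F=1$. This is checked by one eigenvalue computation.

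To \emph{downweight} by scores $\tau_i\ge0$ is to replace $w_i$ by $w_i(1-\tau_i/\tau_{\max})$, where $\tau_{\max}$ is the largest score that has positive weight. At least one positive weight then becomes zero.

The algorithm grows a tree of weight vectors from the root $(1,\dots,1)$. Nodes with $|w|<\alpha/2$ are dropped.
\begin{enumerate}[label=(S\arabic*)]
\item \emph{Irregular nodes.} Choose $A$ violating regularity and put $q_i=x_i\tr Ax_i$. Let $q_-$ be the smallest number such that $\{q_i\le q_-\}$ has mass at least $\alpha/8$, and $q_+$ the largest such that $\{q_i\ge q_+\}$ has mass at least $\alpha/8$. If $q_+-q_->2L$, form two children, each by deleting one of these sets. Otherwise form one child by downweighting with the scores $(q_i-q_-)^2$.

\item \emph{Regular nodes.} Record $w$ as a \emph{candidate}, and compute a set $\mathcal Z\subset\R^d$ by (S3). For each $z\in\mathcal Z$ and each multiple $t$ of $1/4$ with $|t|\le3\sqrt B$, delete the observations with $|z\tr x_i-t|>1/4$. Keep the result as a child if the deleted mass is at least $c_0$.

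\item \emph{Search for a direction.} Cover $[-T,T]$ by $N$ disjoint intervals of length $\Delta$, and start from $\mathcal Z_0=\{0\}$. For each $z\in\mathcal Z_l$ and each interval $J$, apply (S4) to the weights $w^J_i=w_i1\{z\tr x_i\in J\}$. For each vector $e$ returned, put $z+be/(2s)$ in $\mathcal Z_{l+1}$. Let $\mathcal Z$ be the union of the $\mathcal Z_l$ over $l\le\lceil4s^2/b^2\rceil$.

\item \emph{Hermite filter.} The points $x_i$ stay fixed during this step. Given weights $w'$, arrange
\[
M_j=\frac1n\sum_iw'_iH_j(x_i),\qquad 1\le j\le2m,
\]
as a $d^{\lceil j/2\rceil}\times d^{\lfloor j/2\rfloor}$ matrix, with singular values $\sigma_1\ge\sigma_2\ge\cdots$ and singular vectors $U_l,V_l$. Terms beyond the rank are omitted. While some $M_j$ has $\sum_{l\le s}\sigma_l>\rho s$, downweight $w'$ by the scores $|f(x_i)|$, where
\begin{equation}\label{eq:f}
f(x)=\sum_{l\le s}\ip{U_l\otimes V_l}{H_j(x)},
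\end{equation}
and recompute the $M_j$. On termination, rearrange each $U_l$, $l\le s$, of each $M_j$ as a matrix with $d$ rows. Return the first $2s^2$ left singular vectors of all these matrices, with both signs.

\item \emph{Selection.} Let $M$ be the number of candidates in the finished tree, and put $B_*=B(\eta/(2M))$. For a candidate $w$ let $I_w=\{i:w_i\ge1/2\}$, and define its \emph{core} as
\[
\{i\in I_w:\ \Sigma_w\preceq B_*\delta^{-2}\,\Sigma_{w'}\text{ for every candidate $w'$ with }i\in I_{w'}\}.
\]
Go through the candidates in any order. Accept one if its core has at least $(\alpha-4\eta)n$ indices outside the cores already accepted. Return $(\mu_w,\Sigma_w)$ for the accepted candidates.
\end{enumerate}

\subsection{Choices of Hyperparameters}\label{sec:hyper}

All constants depend on $\alpha$ and $k$ only. Choose $0<\eta\le\alpha/8$ such that $\alpha-4\eta$ exceeds both $\omega_k$ and $1/(\lfloor1/\alpha\rfloor+1)$. Put $B(\beta)=5000/\beta^3$, and define in turn
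\begin{gather*}
B=B(\alpha/2),\qquad L^2=\frac{96B^2}{\alpha\eta},\qquad K=\frac{38L^2}{\alpha\eta},\qquad c_0=\frac{\alpha}{32(K+1)},\\
b^2=\frac{\eta c_0}{512B},\qquad \Delta=\frac{\eta b}{8\sqrt m},\qquad \delta^2=\frac{\eta\Delta^2}4,\qquad T^2=\frac{16B}\eta,\\
N=\lceil2T/\Delta\rceil+1,\qquad \nu=\frac\eta N,\qquad \rho=\frac{\nu}{16m3^m},\qquad s=\left\lceil\left(\frac{4C_1}{\nu\rho}\right)^2\right\rceil.
\end{gather*}
Here $C_1$ is the constant of Lemma~\ref{lem:hermite}, which depends only on $m$, $\alpha$, $B$ and $K$. These values are chosen to keep the proofs short and are far from practical.

\section{Theoretical Properties}\label{sec:theory}

\subsection{Accuracy and Running Time}

The threshold $\omega_k$ enters the analysis through one classical fact, in the following uniform version.

\begin{lemma}\label{lem:christoffel}
Let $m=2k$ and $Z\sim\N(0,1)$. For each $t\in\R$ there is a polynomial $g$ of degree at most $m$ such that $\E g(Z)^2\le\omega_k$ and $|g(y)-1|\le e^{\sqrt m|y-t|}-1$ for all $y$.
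\end{lemma}

A near atom of mass above $\omega_k$ therefore makes the average of $g^2$ exceed its Gaussian value, and so leaves a trace in a Hermite moment of order at most $4k$. Steps (S3) and (S4) turn that trace into a direction, although the contaminated data need not resemble a Gaussian sample in any other respect.

\begin{theorem}\label{thm:main}
Let $k\ge1$ and $\omega_k<\alpha\le1$. There is a constant $C=C(\alpha,k)$ such that the following holds for all $p$, all $n\ge p^{2k}$, all $\mu$ and all $\Sigma\succeq0$. The algorithm of Section~\ref{sec:algorithm} uses at most $Cn^4$ operations and returns at most $\lfloor1/\alpha\rfloor$ pairs. With probability at least
\[
1-C\sqrt{p^{2k}\log(2p)/n}
\]
over $Y_1,\dots,Y_n$, for every $\alpha$-clean data set, one of these pairs is $C$-close to $(\mu,\Sigma)$.
\end{theorem}

In particular, that pair gives every eigenvalue within the factor $C$, and it gives the rank and range of $\Sigma$ exactly. The list size cannot be reduced, since the data may contain $\lfloor1/\alpha\rfloor$ distant Gaussian groups.

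\begin{remark}
The model and the guarantee are affine invariant. The estimator becomes exactly affine equivariant if the data are first expressed in the coordinates defined by the first affine basis among the observations, and the output is mapped back.
\end{remark}

\subsection{The Leading Principal Components}

Often only $r\ll p$ components are wanted. The dimension can then be reduced to $O(r)$ before Theorem~\ref{thm:main} is applied. Let $P$ be the projection on the span of the first $r$ eigenvectors of $\Sigma$, where $1\le r<p$ and $\gamma_r>0$.

\begin{theorem}\label{thm:pca}
Let $\epsilon<\min\{1/2,1-\omega_k\}$, and let the observations be independent with law $(1-\epsilon)\N(\mu,\Sigma)+\epsilon Q$ for an arbitrary $Q$. There are a constant $C=C(\epsilon,k)$ and a polynomial time estimator $\widehat\Sigma$ with the following property. If
\[
n\ge C\left\{p\log(2p)+r^{2k}\log(2r)\right\},
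\]
then with probability at least $0.99$,
\[
C^{-1}(\Sigma+\gamma_{r+1}I)\preceq\widehat\Sigma+\gamma_{r+1}I\preceq C(\Sigma+\gamma_{r+1}I),\qquad
\|\widehat P-P\|\le C\sqrt{\gamma_{r+1}/\gamma_r},
\]
where $\widehat P$ projects on the first $r$ eigenvectors of $\widehat\Sigma$.
\end{theorem}

For $r\le p^{1/6}$, every $\epsilon<1/2$ is thus handled with $O(p\log p)$ observations.

\subsection{Computational Lower Bounds}

We use two standard restricted models of computation. A \emph{statistical query algorithm} with sample size parameter $n$ \citep{feldman} adaptively submits functions $f:\R^p\to[0,1]$. If $f$ has expectation $\pi$ under the data distribution, the reply is any number within $\max\{1/n,\sqrt{\pi(1-\pi)/n}\}$ of $\pi$. The \emph{low degree} model asks whether some polynomial of the whole sample separates two distributions.

\begin{theorem}\label{thm:lower}
Let $k\ge1$, $0<\alpha<\omega_{k-1}$, $\zeta\in(0,1)$ and $c=\zeta/(4k)$. For each $\gamma\in(0,1)$ there are distributions
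\[
P_v=\alpha\,\N(0,\Sigma_v)+(1-\alpha)Q_v,\qquad \Sigma_v=I-(1-\gamma)vv\tr,
\]
indexed by unit vectors $v\in\R^p$, with the following properties. Let $v$ be uniformly distributed, $n\le p^{2k-\zeta}$ and $p\ge p_0(\alpha,k,\zeta)$.
\begin{enumerate}
\item Suppose that a statistical query algorithm makes at most $e^{p^c}$ queries to $P_v$ and returns at most $e^{p^c}$ unit vectors. There are valid replies for which, with probability at least $1-2e^{-p^c}$, every returned vector $\widehat v$ has $(v\tr\widehat v)^2<1/2$.
\item For every polynomial $F$ of degree at most $p^c$ in $n$ observations,
\[
\left|\E_v\E_{P_v^{\otimes n}}F-\E_0F\right|\le C(\alpha,k)\,p^{-\zeta/4}\sqrt{\var_0F},
\]
where the subscript $0$ refers to sampling from $\N(0,I)$.
\end{enumerate}
\end{theorem}

The bounds do not depend on the smallest eigenvalue $\gamma$, so the resulting error in \eqref{eq:tolerate} can be made arbitrarily large. The second part bears on estimation because, for small $\gamma$, an estimate satisfying \eqref{eq:tolerate} exhibits a thin slab of probability at least $\alpha/2$. No such slab exists under $\N(0,I)$.

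Suppose that $\alpha$ is not one of the $\omega_j$, and let $k$ be the least integer with $\omega_k<\alpha$. Then Theorems~\ref{thm:main} and~\ref{thm:lower} give the same exponent $2k$. By Wallis' formula, $2k\sim\pi/(2\alpha^2)$ as $\alpha\to0$.

\subsection{Breakdown Point Analysis}

\begin{corollary}\label{cor:breakdown}
Let $n=\lceil p^\kappa\rceil$, and define $\epsilon^*(\kappa)$ as follows.
\begin{center}
\begin{tabular}{lcccc}
\toprule
 & $1<\kappa<2$ & $2<\kappa<4$ & $4<\kappa<6$ & $\kappa>6$\\
\midrule
$\epsilon^*(\kappa)$ & $0$ & $1/3$ & $7/15$ & $1/2$\\
\bottomrule
\end{tabular}
\end{center}
\begin{enumerate}
\item Every $\epsilon<\epsilon^*(\kappa)$ is tolerated by a polynomial time estimator.
\item If $\kappa<6$ and $\epsilon>\epsilon^*(\kappa)$, no statistical query algorithm with polynomially many queries can guarantee \eqref{eq:tolerate} with probability bounded away from zero under Huber contamination of level $\epsilon$. This remains true when $C$ is any function of $p$.
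\item If $\epsilon>1-\omega_{k-1}$ and $n\le r^{2k-\zeta}$, no such algorithm with polynomially many queries in $r$ can guarantee $\|\widehat P-P\|\le1/\sqrt2$ as $r\to\infty$, however small the positive ratio $\gamma_{r+1}/\gamma_r$ is.
\end{enumerate}
\end{corollary}

\begin{remark}
These limits are purely computational. Let $\epsilon<1/2$, and let $S(u)$ be the length of the shortest interval containing half of the values $u\tr X_i$. Slabs have VC dimension $O(p)$, so for $n\ge C(\epsilon)p$ their frequencies in the clean sample are, with high probability, uniformly within $(1/2-\epsilon)/2$ of their probabilities. An interval with half of the data holds at least $(1/2-\epsilon)n$ clean points. An interval with $(1/2+\epsilon)n$ clean points holds half of the data. Hence $u\tr\Sigma u$ is within a known constant factor of $S(u)^2$ for all $u$, and any matrix with this property satisfies \eqref{eq:tolerate}.
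\end{remark}

\section{Conclusion}

For Gaussian data, fast computation and a high breakdown point are compatible in every dimension, and the sample size they require is set by the weights of Gaussian quadrature. A quadratic sample size allows one third of the data to be replaced, and a sextic one allows one half. For a few leading components the powers apply only to their number.

The lower bounds hold in two restricted models. They are evidence about general polynomial time algorithms and not a proof about them, and we do not claim that our estimator belongs to either model. We have not determined the exponent at the threshold values $\alpha=\omega_k$. It would also be useful to reduce the constants and to treat elliptical distributions.

\appendix
\section{Proofs of the Results}

\subsection{Regularity of the Clean Sample}

Let $\E$ denote expectation under $\N(\mu,\Sigma)$, and $\E_n$ the average over all of $Y_1,\dots,Y_n$. For a polynomial $f$ of degree at most $2m$, put
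\[
[f]=\inf\Big\{\sum_l(\E g_l^2)^{1/2}(\E\tilde g_l^2)^{1/2}:\ f=\sum_lg_l\tilde g_l,\ \deg g_l\le m,\ \deg\tilde g_l\le m\Big\}.
\]
The only property of the clean sample that we use is
\begin{equation}\label{eq:R}
\big|\,\E_n|f|-\E|f|\,\big|\le\theta[f]\qquad\text{for all such }f.
\end{equation}

\begin{lemma}\label{lem:prob}
For $m\ge1$ and $\theta\in(0,1)$, condition \eqref{eq:R} fails with probability at most $C_m\theta^{-1}\sqrt{p^m\log(2p)/n}$.
\end{lemma}

\begin{proof}
We may assume $n\ge p^m\log(2p)$. By affine invariance we may take $Y$ standard normal in dimension at most $p$. Let $\phi$ be the vector of the $D\le(p+1)^m$ orthonormal Hermite polynomials of degree at most $m$, and let $\phi_i=\phi(Y_i)$. A representation of $f$ as above gives $f=\phi\tr A\phi$, where the nuclear norm of $A$ is at most the corresponding sum. By symmetrization and contraction \citep[Theorem 4.12]{lt}, the smallest admissible $\theta$ in \eqref{eq:R} has expectation at most
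\[
4\,\E\Big\|\frac1n\sum_i\xi_i\phi_i\phi_i\tr\Big\|,
\]
where the $\xi_i$ are independent signs. For independent centred symmetric $D\times D$ matrices $S_i$, \citet{tropp} proves
\[
\E\Big\|\sum S_i\Big\|\le C\Big(\log(2D)\Big\|\sum\E S_i^2\Big\|\Big)^{1/2}+C\log(2D)\big(\E\max_i\|S_i\|^2\big)^{1/2}.
\]
Gaussian hypercontractivity states that $\E g^4\le9^m(\E g^2)^2$ when $\deg g\le m$. It gives $\big\|\E\,\|\phi\|^2\phi\phi\tr\big\|\le9^mD$. Also $\sqrt{j!}\,H_j(y)=\E(y+\mathrm iZ)^{\otimes j}$ by \eqref{eq:gen}, so
\[
\|\phi(y)\|^2=\sum_{j\le m}\|H_j(y)\|_F^2\le C_m(p+\|y\|^2)^m.
\]
Chi-square tail bounds now give $(\E\max_i\|\phi_i\|^4)^{1/2}\le C_m(p+\log n)^m$. After division by $n$, both terms are at most $C_m\sqrt{p^m\log(2p)/n}$. Markov's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:overlap}
Let $\beta\in(0,1]$, assume \eqref{eq:R} with $\theta\le\beta^3/20000$, and let $|w|_G\ge\beta$.
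\begin{enumerate}[label=(\alph*)]
\item $\E_ng^2\le2\E g^2$ whenever $\deg g\le m$.
\item $\Sigma+(\mu-\mu_w)(\mu-\mu_w)\tr\preceq B(\beta)\,|w|\,\Sigma_w$. Consequently standardization by $w$ maps $\N(\mu,\Sigma)$ to a law $\N(\mu',\Sigma')$ on $\R^d$ with $\Sigma'+\mu'(\mu')\tr\preceq B(\beta)I$.
\item Let $m\ge2$, and let $q=x\tr Ax$ with $A$ symmetric and $\|A\|_F=1$. Then $\E_n(q-\E q)^2\le12B(\beta)^2$. If $w$ is regular, then
\[
\|\Sigma'-I\|_F\le F(\beta):=B(\beta)+\big(4B(\beta)+\sqrt K\big)/\sqrt\beta.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $[g^2]\le\E g^2$.

For (b), let $\ell$ be affine with $\E\ell^2=1$. Then $\Pr(|\ell(Y)|\le t)\le4t$ for all $t>0$. This is trivial for $t\ge1/4$ or constant $\ell(Y)$, and otherwise it holds because a normal variable with second moment one has density at most $1$ on $[-1/4,1/4]$. Now
\[
t^21\{|\ell|\le t\}\le(2t^2-\ell^2)_+=\tfrac12\left(|2t^2-\ell^2|+2t^2-\ell^2\right).
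\]
Take $t=\beta/48$ and apply \eqref{eq:R} to $2t^2-\ell^2$ and to $\ell^2$. The fraction of the $Y_i$ with $|\ell(Y_i)|\le t$ is at most $12t+2\theta/t^2\le\beta/2$. Thus $n^{-1}\sum_iw_i\ell(X_i)^2\ge\beta t^2/2\ge1/B(\beta)$. Applying this to multiples of $u\tr(y-\mu_w)$ proves (b).

For (c), the Gaussian variance of $q$ is
\[
2\,\mathrm{Trace}(A\Sigma'A\Sigma')+4(\mu')\tr A\Sigma'A\mu'\le6B(\beta)^2,
\]
and (a) gives the first claim. Since $\E_wq=\mathrm{Trace}(A)$, the triangle inequality in $L^2$ for the weights $w_i/n$, $i\in G$, yields
\[
\sqrt\beta\,|\E q-\mathrm{Trace}(A)|\le\sqrt{12}\,B(\beta)+\sqrt K.
\]
The supremum of $|\E q-\mathrm{Trace}(A)|$ over $A$ is $\|\Sigma'+\mu'(\mu')\tr-I\|_F$, and $\|\mu'\|^2\le B(\beta)$.
\end{proof}

The next lemma explains why (S4) works. The outliers must contribute an amount of order $s$ to trigger the filter, while the clean data contribute only an amount of order $\sqrt s+\theta s$.

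\begin{lemma}\label{lem:hermite}
Assume \eqref{eq:R}. Suppose that the standardized law satisfies $\|\mu'\|^2\le B$, $\|\Sigma'\|\le B$ and $\|\Sigma'-I\|_F\le F(\alpha/2)$. Then every function of the form \eqref{eq:f}, with orthonormal families $U_l$ and $V_l$, satisfies
\[
\E_n|f|\le C_1(\sqrt s+\theta s),
\]
where $C_1$ depends only on $m$, $B$ and $F(\alpha/2)$.
\end{lemma}

\begin{proof}
Write $x=\mu'+RZ$ with $R=(\Sigma')^{1/2}$ and $Z$ standard normal. Then
\[
e^{t\tr x-\|t\|^2/2}=e^{t\tr\mu'}\,e^{t\tr(\Sigma'-I)t/2}\,e^{(Rt)\tr Z-\|Rt\|^2/2}.
\]
By \eqref{eq:gen}, $H_j(x)$ is a linear combination of the symmetrizations of
\[
(\mu')^{\otimes j_1}\otimes(\Sigma'-I)^{\otimes j_2}\otimes R^{\otimes j_3}H_{j_3}(Z),\qquad j_1+2j_2+j_3=j,
\]
with coefficients free of the dimension. Pairing such a term with a tensor $A$ gives $\ip{A'}{H_{j_3}(Z)}$, where $\|A'\|_F\le\|\mu'\|^{j_1}\|\Sigma'-I\|_F^{j_2}\|R\|^{j_3}\|A\|_F$. Hence
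\begin{equation}\label{eq:L2}
\E\ip A{H_j(x)}^2\le C\|A\|_F^2\qquad(j\le2m).
\end{equation}
In particular, $\E|f|\le C\sqrt s$.

Next put $a=\lceil j/2\rceil$ and $a'=\lfloor j/2\rfloor$, both at most $m$. Compare the terms of degree $a$ in $t$ and degree $a'$ in $u$ in
\[
e^{(t+u)\tr x-\|t+u\|^2/2}=e^{-t\tr u}\,e^{t\tr x-\|t\|^2/2}\,e^{u\tr x-\|u\|^2/2}.
\]
Tensor powers span the symmetric tensors. We therefore obtain, for symmetric $U$ and $V$ of orders $a$ and $a'$,
\[
\ip{U\otimes V}{H_j(x)}=\sum_{i=0}^{a'}c_{j,i}\sum_{\iota\in\{1,\dots,d\}^i}\ip{U(\iota)}{H_{a-i}(x)}\,\ip{V(\iota)}{H_{a'-i}(x)}.
\]
Here $U(\iota)$ is the slice of $U$ whose first $i$ indices are $\iota$, and $c_{j,i}$ depends only on $j$ and $i$. By \eqref{eq:L2} and the Cauchy--Schwarz inequality over $\iota$, we have $[\ip{U\otimes V}{H_j}]\le C\|U\|_F\|V\|_F$. Symmetrizing $U_l$ and $V_l$ leaves $f$ unchanged and does not increase their norms. Thus $[f]\le Cs$, and \eqref{eq:R} gives the result.
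\end{proof}

\subsection{Proof of Lemma~\ref{lem:christoffel}}

Let $\mathcal K(t,y)=\sum_{j\le m}h_j(t)h_j(y)$ and $g(y)=\mathcal K(t,y)/\mathcal K(t,t)$. Then $g(t)=1$ and $\E g(Z)^2=1/\mathcal K(t,t)$. The relations $h_j'=\sqrt j\,h_{j-1}$ and $th_j=\sqrt{j+1}\,h_{j+1}+\sqrt j\,h_{j-1}$ give
\[
\frac{d}{dt}\mathcal K(t,t)=2\sum_{j=1}^{2k}\sqrt j\,h_j(t)h_{j-1}(t)=2t\sum_{j=1}^kh_{2j-1}(t)^2.
\]
So $\mathcal K(t,t)$ is smallest at $t=0$. Its value there is, by induction on $k$,
\begin{equation}\label{eq:K0}
\sum_{j=0}^kh_{2j}(0)^2=\sum_{j=0}^k4^{-j}\binom{2j}j=\frac1{\omega_k}.
\end{equation}
Finally, the formula for $h_j'$ and the Cauchy--Schwarz inequality give $|g^{(i)}(t)|\le m^{i/2}$. Taylor's formula proves the bound on $|g(y)-1|$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

\paragraph{Size of the tree.}
Step (S4) returns at most $8ms^3$ vectors. Hence the size of $\mathcal Z$, and the number of children of any node, are bounded by constants. Every edge of the tree that is not a downweighting removes mass at least $c_0$, so a path has at most $1/c_0$ such edges. A downweighting produces only one child and occurs at most $n$ times on a path. The tree therefore has $O(n)$ nodes and at most $M_0=M_0(\alpha,k)$ candidates.

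Each call of (S4) makes at most $n$ iterations. All matrices involved have at most $p^m\le n$ rows and columns, and each is formed and decomposed in $O(n^3)$ operations. The total is $O(n^4)$. Step (S5) accepts at most $1/(\alpha-4\eta)$ candidates, hence at most $\lfloor1/\alpha\rfloor$.

From now on assume \eqref{eq:R} with
\[
\theta=\min\left\{\frac{\nu\rho}{4C_1},\ \frac1{20000}\Big(\frac{\eta}{2M_0}\Big)^3\right\}.
\]
By Lemma~\ref{lem:prob} this event has the stated probability. The rest of the argument is deterministic.

Call a step \emph{safe} if at most a fraction $\eta$ of the mass it removes belongs to $G$. Call a node \emph{good} if it is reached from the root by safe steps. The total mass removed is at most one, so a good node satisfies
\begin{equation}\label{eq:good}
\sum_{i\in G}(1-w_i)\le\eta n,\qquad |w|_G\ge\alpha-\eta.
\end{equation}
It is not dropped, and Lemma~\ref{lem:overlap} applies to it with $\beta=\alpha/2$. For a downweighting with scores $\tau_i=\tau(X_i)$, where $\tau$ is a nonnegative function, the fraction of the removed mass that belongs to $G$ is at most
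\begin{equation}\label{eq:ratio}
\frac{\E_n\tau}{n^{-1}\sum_iw_i\tau_i}.
\end{equation}

\paragraph{A good irregular node has a good child.}
By Lemma~\ref{lem:overlap}(c), the indices in $G$ with $|q_i-\E q|>L$ have mass at most $12B^2/L^2=\alpha\eta/8$. If $q_+-q_->2L$, one of the two deleted sets avoids the interval $[\E q-L,\E q+L]$. That set has mass at least $\alpha/8$, so its deletion is safe.

Suppose instead that $q_+-q_-\le2L$. The mass outside $[q_-,q_+]$ is less than $\alpha/4$. Some $i\in G$ therefore has $q_i\in[q_-,q_+]$ and $|q_i-\E q|\le L$, and so $|q_--\E q|\le3L$. The numerator of \eqref{eq:ratio} is at most $24B^2+18L^2\le19L^2$. The denominator is at least $|w|\var_w(q)>\alpha K/2=19L^2/\eta$. The downweighting is safe.

\medskip
Now let $w$ be good and regular, and suppose that $u\tr\Sigma'u\le\delta^2$ for some unit vector $u\in\R^d$. The next three paragraphs show that this node also has a good child.

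\paragraph{Conditioning produces an atom.}
Let $z$ satisfy $b<\|u-z\|\le1$, and put $v=(u-z)/\|u-z\|$. Let $G_0$ consist of the $i\in G$ with $|u\tr(x_i-\mu')|\le\Delta$ and $|z\tr x_i|\le T$. Since $\|z\|\le2$, Lemma~\ref{lem:overlap} and Markov's inequality bound the mass of $G\setminus G_0$ by $2\delta^2/\Delta^2+8B/T^2=\eta$. Summing over the $N$ intervals,
\[
\sum_J\left(|w^J|_{G_0}-(\alpha-3\eta)|w^J|\right)\ge(\alpha-2\eta)-(\alpha-3\eta)=\eta.
\]
So for some $J$, the set $I=\{i\in G_0:z\tr x_i\in J\}$ satisfies
\begin{equation}\label{eq:atom}
|w^J|_I\ge(\alpha-3\eta)|w^J|+\nu.
\end{equation}
On $I$, each of $u\tr x_i$ and $z\tr x_i$ is within $\Delta$ of a constant. Hence there is a number $t$ with $|v\tr x_i-t|\le2\Delta/b=\eta/(4\sqrt m)$ for all $i\in I$.

\paragraph{The Hermite filter detects the atom.}
Apply (S4) to $w^J$. By Lemma~\ref{lem:hermite} and the choices of $s$ and $\theta$, the numerator of \eqref{eq:ratio} is at most $\nu\rho s/2$ in every iteration. The denominator exceeds $\rho s$. The set $G$ thus loses mass at most $\nu/2$ in all, and by \eqref{eq:atom} the final weights satisfy
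\[
|w'|_I\ge(\alpha-3\eta)|w'|+\nu/2.
\]
Let $g$ be the polynomial of Lemma~\ref{lem:christoffel} for the point $t$. Then $g(v\tr x_i)^2\ge1-\eta$ on $I$, so
\[
\frac1n\sum_iw'_i\,g(v\tr x_i)^2\ge(\alpha-4\eta)|w'|+\frac\nu4\ge\omega_k|w'|+\frac\nu4.
\]
Expand $g^2=\sum_{j\le2m}a_jh_j$. We have $a_0\le\omega_k$, and $|a_j|\le3^m$ by hypercontractivity. It follows that $\sum_{j=1}^{2m}a_j\ip{M_j}{v^{\otimes j}}\ge\nu/4$, and so $|\ip{M_j}{v^{\otimes j}}|\ge2\rho$ for some $j\ge1$.

For this matrix $\sum_{l\le s}\sigma_l\le\rho s$, so the part beyond the first $s$ singular values has operator norm at most $\rho$. With $a=\lceil j/2\rceil$ we obtain
\[
\sum_{l\le s}\sigma_l\,|\ip{U_l}{v^{\otimes a}}|\ge\rho,
\]
and hence $|\ip{U_l}{v^{\otimes a}}|\ge1/s$ for some $l\le s$.

Regard this $U_l$ as a matrix with $d$ rows, with singular values $\lambda_i$ and left singular vectors $e_i$. Then $\sum_i\lambda_i^2=1$ and $\sum_i\lambda_i^2(e_i\tr v)^2\ge1/s^2$. The indices $i>2s^2$ have $\lambda_i^2\le1/(2s^2)$, so they contribute at most $1/(2s^2)$ to the last sum. Therefore (S4) returns a unit vector $e$ with $e\tr v\ge1/(2s)$.

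\paragraph{The search yields a safe deletion.}
For this vector $e$,
\[
\Big\|u-z-\frac{be}{2s}\Big\|^2\le\|u-z\|^2-\frac{b\|u-z\|}{2s^2}+\frac{b^2}{4s^2}\le\|u-z\|^2-\frac{b^2}{4s^2}.
\]
Starting from $z=0$ and repeating the last two paragraphs, we find that $\mathcal Z$ contains a vector $z$ with $\|u-z\|\le b$.

Under the standardized Gaussian law, $z\tr x$ has standard deviation at most $\delta+b\sqrt B\le2b\sqrt B$. Its mean is at most $2\sqrt B$ in absolute value, so one of the values $t$ in (S2) is within $1/8$ of it. By Lemma~\ref{lem:overlap}(a), the corresponding deletion removes mass at most $64\cdot2\cdot4b^2B=\eta c_0$ from $G$.

To bound the total mass removed, write $W=(z\tr x-t)/\|z\|=y-t'$ with $y=z\tr x/\|z\|$. Since $w$ is regular, $\E_wy=0$, $\E_wy^2=1$ and $\E_wy^4\le K+1$. Thus $\E_wW^2=1+(t')^2$ and $\E_wW^4\le8(K+1)(\E_wW^2)^2$. By the Paley--Zygmund inequality, $|W|>1/2$ on at least a fraction $1/(16(K+1))$ of the mass. All these observations are deleted, because $\|z\|\ge1/2$. The deleted mass is therefore at least $c_0$. So the child is kept, and the step is safe.

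\paragraph{Selection.}
The tree is finite, so following good children leads to a good regular node $w^*$ at which $\Sigma'\succeq\delta^2I$. By Lemma~\ref{lem:overlap}(b) the range of $\Sigma$ lies in that of $\Sigma_{w^*}$, and hence $\Sigma_{w^*}\preceq\delta^{-2}\Sigma$. By \eqref{eq:good}, the set $I_{w^*}\cap G$ has at least $(\alpha-2\eta)n$ elements.

Call a candidate $w$ \emph{relevant} if $I_w\cap G$ has at least $\eta n/M$ elements. Lemma~\ref{lem:overlap} applies to a relevant candidate with $\beta=\eta/(2M)$. It gives $\Sigma\preceq B_*\Sigma_w$, so that $\Sigma_{w^*}\preceq B_*\delta^{-2}\Sigma_w$. The sets $I_w$ of the other candidates contain at most $\eta n$ elements of $G$ in all. The core of $w^*$ therefore contains at least $(\alpha-3\eta)n$ elements of $G$.

Whether or not $w^*$ is accepted, at least $\eta n$ of these elements lie in accepted cores. Some accepted candidate $w$ has at least $\eta n/M$ of them in its core. This candidate is relevant, and its core meets $I_{w^*}$. Hence
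\[
B_*^{-1}\Sigma\preceq\Sigma_w\preceq B_*\delta^{-2}\Sigma_{w^*}\preceq B_*\delta^{-4}\Sigma.
\]
In the coordinates standardized by $w$, the eigenvalues of $\Sigma'$ are thus bounded away from zero and infinity. Lemma~\ref{lem:overlap} bounds $\|\mu'\|$ and $\|\Sigma'-I\|_F$. Consequently $\|(\Sigma')^{-1/2}\mu'\|$ and $\|(\Sigma')^{-1}-I\|_F$ are bounded by constants. These are the two remaining quantities in the definition of $C$-closeness. \qed

\subsection{Proof of Theorem~\ref{thm:pca}}

Choose $\alpha$ with $\max\{1/2,\omega_k\}<\alpha<1-\epsilon$, and split the sample into two halves. By Hoeffding's inequality both halves are $\alpha$-clean, except with probability $2e^{-c'n}$ for some $c'>0$. Put $\eta_0=\alpha-1/2$, $B_0=B(\eta_0)$ and $R=\lceil4B_0(r+1)/\eta_0\rceil$. From the first half we construct an orthogonal projection $\Pi$ of rank at most $R$ such that
\begin{equation}\label{eq:reduce}
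\|(I-\Pi)\Sigma(I-\Pi)\|\le4B_0\gamma_{r+1}/\eta_0.
\end{equation}
If $p\le R$, take $\Pi=I$. Otherwise we use the whitened scores of \citet{dkklt}. Until $\Pi$ is constructed, $n$, $G$ and $\E_n$ refer to the first half. By Lemma~\ref{lem:prob} we may assume \eqref{eq:R} with $m=1$ and $\theta=\eta_0^3/20000$.

Start from unit weights. Let $(\lambda_l,e_l)$ be the eigenpairs of $|w|\Sigma_w$ in decreasing order, and downweight by
\[
\tau(y)=\sum_{l\le R}\lambda_l^{-1}\big(e_l\tr(y-\mu_w)\big)^2.
\]
Repeat, and stop when $\lambda_R=0$ or when the next step would make $|w|<1/2$. Let $\Pi$ project on the final $e_1,\dots,e_R$.

Throughout, $|w|_G\ge1/2-(1-\alpha)=\eta_0$, so Lemma~\ref{lem:overlap}(b) applies. The matrix $\Sigma+(\mu-\mu_w)(\mu-\mu_w)\tr$ is the sum of two positive semidefinite matrices. One has rank at most $r+1$ and is bounded by $B_0|w|\Sigma_w$. The other is bounded by $\gamma_{r+1}I$. Therefore
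\[
\E\tau\le B_0(r+1)+R\gamma_{r+1}/\lambda_R,\qquad \frac1n\sum_iw_i\tau(X_i)=R.
\]
By Lemma~\ref{lem:overlap}(a), the ratio \eqref{eq:ratio} is at most $\eta_0$ whenever $\lambda_R>4\gamma_{r+1}/\eta_0$.

Suppose that this inequality held at termination. The quadratic form $u\tr|w|\Sigma_wu=\min_tn^{-1}\sum_iw_i(u\tr X_i-t)^2$ is monotone in $w$, so the inequality held at all earlier steps too. Even after the rejected step, $G$ would then retain mass at least $\alpha-\eta_0=1/2$. This contradicts the stopping rule. So the final $\lambda_R$ is at most $4\gamma_{r+1}/\eta_0$, and Lemma~\ref{lem:overlap}(b) gives \eqref{eq:reduce}.

The second half is independent of $\Pi$. Applied to its projection, Theorem~\ref{thm:main} gives a matrix $\widehat\Sigma$ within constant factors of $\Pi\Sigma\Pi$. By \eqref{eq:reduce}, the norms $\|\Sigma^{1/2}u\|$ and $\|\Sigma^{1/2}\Pi u\|$ differ by at most a constant times $\sqrt{\gamma_{r+1}}\,\|u\|$. This proves the first assertion, with a constant $C'$.

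That assertion implies $\widehat\gamma_{r+1}+\gamma_{r+1}\le2C'\gamma_{r+1}$. For a unit vector $u$ with $\widehat Pu=0$ we then have
\[
\gamma_r\|Pu\|^2\le u\tr\Sigma u\le C'(\widehat\gamma_{r+1}+\gamma_{r+1})\le2(C')^2\gamma_{r+1}.
\]
Since $P$ and $\widehat P$ have the same rank, $\|\widehat P-P\|=\|P(I-\widehat P)\|$, and the second assertion follows. The failure probabilities sum to less than $0.01$ when $C$ is large. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

\paragraph{The distributions.}
For a univariate polynomial $g$ put $\mathcal L(g)=\E g(Z)-\alpha g(0)$. The odd Hermite polynomials vanish at zero. So \eqref{eq:K0} and the Cauchy--Schwarz inequality give $g(0)^2\le\E g(Z)^2/\omega_{k-1}$ whenever $\deg g\le2k-1$. As $\alpha<\omega_{k-1}$, the form $\mathcal L(g\tilde g)$ is an inner product on these polynomials.

Let $\mathcal J$ be the self-adjoint operator on this space that represents the form $\mathcal L(yg\tilde g)$. Then $\mathcal J^i1=y^i$ for $i\le2k-1$, and so $\ip{\mathcal J^i1}{1}=\mathcal L(y^i)$ for $i\le4k-1$. Add an atom of mass $\alpha$ at zero to the spectral measure of $\mathcal J$ at the vector $1$. The result is the law of a finitely valued variable $W$ that has the first $4k-1$ moments of $\N(0,1)$ and satisfies $\Pr(W=0)\ge\alpha$.

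Under $P_v$, let $v\tr X$ be distributed as $\sqrt{1-\gamma}\,W+\sqrt\gamma\,Z$ with $Z$ independent of $W$, and let the component orthogonal to $v$ be independent and standard normal. Then $P_v$ has the stated form. Its density relative to $\N(0,I)$ has the $L^2$ expansion
\begin{equation}\label{eq:density}
1+\sum_{j\ge4k}a_jh_j(v\tr x),\qquad a_j=(1-\gamma)^{j/2}\,\E h_j(W).
\end{equation}
Cram\'er's inequality $|h_j(y)|\le1.1\,e^{y^2/4}$ shows that $|a_j|\le A$ for a constant $A=A(\alpha,k)\ge1$.

For independent uniform unit vectors $v$ and $v'$, the odd moments of $v\tr v'$ vanish, and
\begin{equation}\label{eq:psi}
\psi_t:=\E(v\tr v')^{2t}=\prod_{i=0}^{t-1}\frac{2i+1}{p+2i}\le\min\left\{\Big(\frac{2t}p\Big)^t,\ \Big(1+\frac{2t}p\Big)^{-(p-1)/2}\right\}.
\end{equation}
The second bound follows because the $i$-th factor is at most $\exp\{-(p-1)/(p+2i)\}$.

\paragraph{Statistical queries.}
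We follow the moment method of \citet{dkrs}. Expand a query as $f=\sum_j\ip{f_j}{H_j}$ with symmetric $f_j$, so that $\|f_j\|_F^2\le\var_0f$ for $j\ge1$. By \eqref{eq:density},
\[
D(v):=\E_{P_v}f-\E_0f=\sum_{j\ge4k}a_j\ip{f_j}{v^{\otimes j}}.
\]
Let $l=\lceil p^c\rceil$. Since $\|\E v^{\otimes2lj}\|_F^2=\psi_{lj}$, we have $\E\ip{f_j}{v^{\otimes j}}^{2l}\le\|f_j\|_F^{2l}\psi_{lj}^{1/2}$. Minkowski's inequality gives
\[
\big(\E D(v)^{2l}\big)^{1/(2l)}\le A\sqrt{\var_0f}\,\sum_{j\ge4k}\psi_{lj}^{1/(4l)}.
\]

Put $j_0=\lfloor p/(100l)\rfloor$ and split the sum into three ranges.
\begin{itemize}
\item For $j\le j_0$ the terms are at most $(2lj/p)^{j/4}$, and each of these bounds is at most half the previous one. Their sum is at most $2(8kl/p)^k$.
\item For $j_0<j\le p^2$ each term is at most $2^{-j_0}$, since $\psi_t$ is decreasing.
\item For $j>p^2$ the second bound in \eqref{eq:psi} shows that the terms are at most $j^{-(p-1)/(16l)}\le j^{-j_0-2}$. Their sum is at most $2^{-j_0}$.
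\end{itemize}
For large $p$ the whole sum is thus at most $3(8kl/p)^k$, which is $o(n^{-1/2})$. By Markov's inequality, $D(v)^2\le\var_0f/(2n)$ except with probability $e^{-2l}$.

Write $\pi=\E_{P_v}f$. Since $f$ takes values in $[0,1]$, we have $\var_0f\le\pi(1-\pi)+|D(v)|$. The last bound on $D(v)^2$ then implies $|D(v)|\le\max\{1/n,\sqrt{\pi(1-\pi)/n}\}$. So $\E_0f$ is a valid reply.

Reply with $\E_0f$ whenever this is valid, and with $\pi$ otherwise. Fix the internal randomness of the algorithm, and consider its run when every reply is $\E_0f$. This run does not depend on $v$. By a union bound it coincides with the actual run except with probability $e^{p^c}e^{-2l}\le e^{-p^c}$. Each of its output vectors has $(v\tr\widehat v)^2\ge1/2$ with probability at most $2e^{-p/4}$. A second union bound proves the first part.

\paragraph{Low degree polynomials.}
The calculation is the standard one for a hidden direction; see \citet{mw}. Put $a_0=1$ and $a_j=0$ for $0<j<4k$. Since $\E_0h_j(v\tr X)h_j((v')\tr X)=(v\tr v')^j$, the projection of the likelihood ratio on polynomials of degree at most $p^c$ has squared norm
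\[
\sum_{j_1+\dots+j_n\le p^c}a_{j_1}^2\cdots a_{j_n}^2\,\E(v\tr v')^{j_1+\dots+j_n}.
\]
A nonzero term of total degree $t$ has at most $t/(4k)$ nonzero indices. There are at most $2^tn^{t/(4k)}$ such terms. By \eqref{eq:psi}, the terms with $t>0$ sum to at most
\[
\sum_{t\ge4k}\left(2(nA^2)^{1/(4k)}p^{(c-1)/2}\right)^t\le\sum_{t\ge4k}\big(2Ap^{-c/2}\big)^t\le C(\alpha,k)\,p^{-\zeta/2}.
\]
The Cauchy--Schwarz inequality proves the second part. \qed

\subsection{Proof of Corollary~\ref{cor:breakdown}}

The first part is Theorem~\ref{thm:main} with $k=1,2,3$, because $1-\omega_1=1/3$, $1-\omega_2=7/15$ and $1-\omega_3>1/2$.

For the second part apply Theorem~\ref{thm:lower} with $k=1,2,3$ in the first three columns, and with $\gamma=1/(2C^2)$. Suppose that $\widehat\Sigma$ satisfies \eqref{eq:tolerate} for $\Sigma_v$, and let $\widehat v$ be a unit eigenvector for its smallest eigenvalue. Then
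\[
1-(v\tr\widehat v)^2\le\widehat v\tr\Sigma_v\widehat v\le C\,\widehat v\tr\widehat\Sigma\widehat v\le C\,v\tr\widehat\Sigma v\le C^2\gamma=\tfrac12.
\]
By Theorem~\ref{thm:lower} the probability of this event tends to zero.

For the third part use the distributions $P_v$ in the first $r+1$ coordinates, and set the others to zero. Then $\gamma_{r+1}/\gamma_r=\gamma$. A projection $\widehat P$ of rank $r$ annihilates some unit vector $\widehat v$ supported on these coordinates. This vector satisfies $1-(v\tr\widehat v)^2=\|P\widehat v\|^2\le\|\widehat P-P\|^2$, and Theorem~\ref{thm:lower} applies again. \qed

\begin{thebibliography}{99}\small
\bibitem[Akhiezer(1965)]{akhiezer} N.~I. Akhiezer. \emph{The Classical Moment Problem}. Oliver and Boyd, 1965.
\bibitem[Bakshi and Kothari(2021)]{bk} A.~Bakshi and P.~K. Kothari. List-decodable subspace recovery: dimension independent error in polynomial time. \emph{SODA}, 2021.
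\bibitem[Chen et~al.(2018)]{cgr} M.~Chen, C.~Gao and Z.~Ren. Robust covariance and scatter matrix estimation under Huber's contamination model. \emph{Annals of Statistics}, 46, 2018.
\bibitem[Chen et~al.(2021)]{ckm} S.~Chen, A.~Klivans and R.~Meka. Learning deep ReLU networks is fixed-parameter tractable. \emph{FOCS}, 2021.
\bibitem[Diakonikolas et~al.(2016)]{dkk16} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li, A.~Moitra and A.~Stewart. Robust estimators in high dimensions without the computational intractability. \emph{FOCS}, 2016.
\bibitem[Diakonikolas et~al.(2017)]{dks17} I.~Diakonikolas, D.~Kane and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.
\bibitem[Diakonikolas et~al.(2018a)]{dkk18} I.~Diakonikolas, G.~Kamath, D.~Kane, J.~Li, A.~Moitra and A.~Stewart. Robustly learning a Gaussian: getting optimal error, efficiently. \emph{SODA}, 2018.
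\bibitem[Diakonikolas et~al.(2018b)]{dks18} I.~Diakonikolas, D.~Kane and A.~Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. \emph{STOC}, 2018.
\bibitem[Diakonikolas et~al.(2021a)]{dkklt} I.~Diakonikolas, D.~Kane, D.~Kongsgaard, J.~Li and K.~Tian. List-decodable mean estimation in nearly-PCA time. \emph{NeurIPS}, 2021.
\bibitem[Diakonikolas et~al.(2021b)]{dkpps} I.~Diakonikolas, D.~Kane, A.~Pensia, T.~Pittas and A.~Stewart. Statistical query lower bounds for list-decodable linear regression. \emph{NeurIPS}, 2021.
\bibitem[Diakonikolas et~al.(2023a)]{dklpp} I.~Diakonikolas, D.~Kane, J.~C.~H. Lee, A.~Pensia and T.~Pittas. A spectral algorithm for list-decodable covariance estimation in relative Frobenius norm. \emph{NeurIPS}, 2023.
\bibitem[Diakonikolas et~al.(2023b)]{dkrs} I.~Diakonikolas, D.~Kane, L.~Ren and Y.~Sun. SQ lower bounds for non-Gaussian component analysis with weaker assumptions. \emph{NeurIPS}, 2023.
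\bibitem[Diakonikolas et~al.(2025)]{dikz} I.~Diakonikolas, G.~Iakovidis, D.~Kane and N.~Zarifis. Robust learning of multi-index models via iterative subspace approximation. Preprint, 2025.
\bibitem[Feldman et~al.(2017)]{feldman} V.~Feldman, E.~Grigorescu, L.~Reyzin, S.~Vempala and Y.~Xiao. Statistical algorithms and a lower bound for detecting planted cliques. \emph{Journal of the ACM}, 64, 2017.
\bibitem[Hardt and Moitra(2013)]{hm} M.~Hardt and A.~Moitra. Algorithms and hardness for robust subspace recovery. \emph{COLT}, 2013.
\bibitem[Ivkov and Kothari(2022)]{ik} M.~Ivkov and P.~K. Kothari. List-decodable covariance estimation. \emph{STOC}, 2022.
\bibitem[Karmalkar et~al.(2019)]{kkk} S.~Karmalkar, A.~Klivans and P.~K. Kothari. List-decodable linear regression. \emph{NeurIPS}, 2019.
\bibitem[Lai et~al.(2016)]{lrv} K.~Lai, A.~Rao and S.~Vempala. Agnostic estimation of mean and covariance. \emph{FOCS}, 2016.
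\bibitem[Ledoux and Talagrand(1991)]{lt} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer, 1991.
\bibitem[Mao and Wein(2021)]{mw} C.~Mao and A.~S. Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081, 2021.
\bibitem[Maronna(1976)]{maronna} R.~A. Maronna. Robust M-estimators of multivariate location and scatter. \emph{Annals of Statistics}, 4, 1976.
\bibitem[Novikov(2025)]{novikov} G.~Novikov. Nearly optimal robust covariance and scatter matrix estimation beyond Gaussians. arXiv:2502.06564, 2025.
\bibitem[Raghavendra and Yau(2020)]{ry} P.~Raghavendra and M.~Yau. List decodable learning via sum of squares. \emph{SODA}, 2020.
\bibitem[Rousseeuw(1985)]{rousseeuw} P.~J. Rousseeuw. Multivariate estimation with high breakdown point. In \emph{Mathematical Statistics and Applications}, Reidel, 1985.
\bibitem[Roy et~al.(2023)]{roy} S.~Roy, A.~Basu and A.~Ghosh. Robust principal component analysis using density power divergence. arXiv:2309.13531, 2023.
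\bibitem[Storozhenko(2026)]{storozhenko} A.~Storozhenko. On the SoS certifiability of log-concave distributions. arXiv:2609.30105, 2026.
\bibitem[Tropp(2016)]{tropp} J.~A. Tropp. The expected norm of a sum of independent random matrices: an elementary approach. In \emph{High Dimensional Probability VII}, Birkh\"auser, 2016.
\bibitem[Zhu et~al.(2022)]{zjs} B.~Zhu, J.~Jiao and J.~Steinhardt. Robust estimation via generalized quasi-gradients. \emph{Information and Inference}, 11, 2022.
\end{thebibliography}

\end{document}
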